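# Local times, Hausdorff measure and level sets of Weierstrass functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every rational $b>1$ and every $\lambda\in(1/b,1)$, the Weierstrass function $\sum\lambda^j\cos(2\pi b^jx)$ has a jointly Hölder continuous local time. Its graph has positive and finite Hausdorff measure in dimension $D=2+\log_b\lambda$, and has Assouad dimension $D$. Every level set has finite $(D-1)$-dimensional measure. The same holds for any real analytic generator, unless the sum is itself analytic. The method also gives the dimension formula for all Lipschitz generators whose sum is not Lipschitz, for every real $b$ outside an explicit countable set.

## 1. Introduction

Let $b>1$ and $1/b<\lambda<1$, and let $\phi:\mathbb R\to\mathbb R$ be Lipschitz and 1-periodic. Put
$$W(x)=\sum_{j\ge0}\lambda^j\phi(b^jx),\qquad \lambda=b^{-\alpha},\qquad D=2-\alpha .$$
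The classical case is $\phi(x)=\cos2\pi x$, where $W$ is nowhere differentiable [Ha].

### Known results

*Dimension.* Mandelbrot conjectured that the classical graph has Hausdorff dimension $D$. For integer $b$, Barański, Bárány and Romanowska [BBR] proved this for $\lambda$ in an interval $(\lambda_b,1)$, and Shen [Sh] proved it for all $\lambda$. For integer $b$ and analytic $\phi$, Ren and Shen [RS] showed that either $W$ is analytic or the dimension is $D$. Li, Pan, Tong and Xu [LPTX] extended this dichotomy to $\phi\in C^r$, $r>1$, again for integer $b$. Takagi functions are treated in [BHR]. The very recent preprint [P1], of which we have seen only excerpts, appears to extend the analytic dichotomy to all real bases. We therefore claim no novelty for the value of the Hausdorff dimension when $\phi$ is analytic.

Knowing the dimension leaves the finer questions open.

*Local time.* Geman and Horowitz [GH] asked whether functions such as $W$ have a local time, that is, whether the image of Lebesgue measure is absolutely continuous. This is known for randomized series [Ro], and for the classical function when $b$ is sufficiently large [P2].

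*Assouad dimension and level sets.* Fraser [Fr, Question 17.11.1] asked for the Assouad dimension of the graph. The best bounds we know are due to Chrontsios-Garitsis [CG]: for integer $b$, the classical graph has Assouad dimension less than 2, and its level sets have Assouad dimension less than 1.

*Hausdorff measure.* We know of no earlier result deciding whether $\mathcal H^D$ of the classical graph is positive.

### New results

**Theorem A.** *Let $b>1$ be rational and $\phi$ real analytic, and suppose that $W$ is not real analytic. Let $f=W+g$, where $g:[0,1]\to\mathbb R$ is Lipschitz. Then for every interval $J\subset[0,1]$ the measure $f_*(\mathrm{Leb}|_J)$ has a density $L_J$, and for all $y,y'$,*
$$L_J(y)\le C|J|^{1-\alpha},\qquad |L_J(y)-L_J(y')|\le C|J|^{1-\alpha}\Big(\frac{|y-y'|}{|J|^\alpha}\Big)^{\kappa}.$$
*Here $\kappa>0$ depends only on $\phi,b,\lambda$, and $C$ depends also on $\operatorname{Lip}g$.*

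In particular, the local time $L_{[0,x]}(y)$ is jointly Hölder continuous in $(x,y)$.

**Corollary.** *Under the same hypotheses:*

1. *The graph of $f$ over a Borel set $A\subset[0,1]$ has $\mathcal H^D$-measure between $C^{-1}|A|$ and $C|A|$.*
2. *The graph has Assouad dimension $D$.*
3. *For every $y$, the level set $f^{-1}(y)$ has Assouad dimension at most $D-1$, and $\mathcal H^{D-1}(f^{-1}(y))\le C$.*
4. *We have $\mathcal H^{D-1}(f^{-1}(y))>0$ for all $y\in f([0,1])$ outside a closed set of dimension less than 1.*

This covers the classical function for all the parameters in [Sh]. Since $g$ is arbitrary, part 3 bounds the intersection of the graph of $W$ with every Lipschitz graph.

Analyticity cannot be replaced by smoothness in Theorem A (see §5). For the dimension formula, however, Lipschitz regularity is enough.

**Theorem B.** *Let $b>1$ be a real number such that $1/b$ is not an algebraic integer, and let $\phi$ be Lipschitz. Then either $W$ is Lipschitz, or its graph over every Borel set of positive measure has Hausdorff dimension $D$.*

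Every rational and every transcendental $b>1$ is allowed in Theorem B. We do not treat the countably many excluded bases, and we do not prove Theorem A for irrational $b$.

### Method

We split an oscillatory integral, localized near a level set, along a tree of intervals. If there is no cancellation, then at most nodes the contributions of the children point in the same direction. This cannot happen at two nodes on which the functions differ by a small tilt (Lemma 3.1). Periodicity of $\phi$ forces such pairs of nodes to exist.

The cancellation mechanism is Dolgopyat's [Do], in the spirit of Dyatlov and Jin [DJ]. The tilts are differences of the slope functions used in [Sh], and Lemma 4.1 is a version of the non-degeneracy condition of [RS]. Two nearly parallel directions along a fibre of positive dimension are also compared in [LPTX], following M. Wu, by means of sumset estimates. The end of §6 is a variant of local entropy averages [HS]. The proofs below use none of these results.

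## 2. Preliminaries

Write $W_p(x)=\sum_{0\le j<p}\lambda^j\phi(b^jx)$. Then $|W-W_p|\le C\lambda^p$, and $W$ is $\alpha$-Hölder. For analytic $\phi$ we have $|W_p^{(v)}|\le C_v(\lambda b^v)^p$ for $v\ge1$. For $\psi\in L^1(\mathbb R)$ put $\psi_\delta(t)=\delta^{-1}\psi(t/\delta)$ and $\hat\psi(\xi)=\int\psi(t)e^{-it\xi}dt$.

Let $\Omega\subset(\mathbb R/\mathbb Z)^{\mathbb Z}$ be the closure of $\{(b^jx)_j:x\in\mathbb R\}$. It is a compact group, with Haar measure $\mathbb P$ and expectation $\mathbb E$. Write $\theta+t=(\theta_j+b^jt)_j$ and $(\sigma\theta)_j=\theta_{j+1}$.

The characters of $\Omega$ are indexed by $\xi=\sum n_jb^j\in\mathbb Z[b,1/b]$, through $e_\xi(\theta)=\exp(2\pi i\sum n_j\theta_j)$. They satisfy
$$e_\xi(\theta+t)=e^{2\pi i\xi t}e_\xi(\theta),\qquad e_\xi\circ\sigma=e_{b\xi}.$$
In particular, $\sigma$ is a mixing automorphism. Define
$$f_\theta(t)=\sum_{j\in\mathbb Z}\lambda^j\big(\phi(\theta_j+b^jt)-\phi(\theta_j)\big).$$
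This function is continuous in $(\theta,t)$ and uniformly $\alpha$-Hölder in $t$. The difference $f_0-W$ is Lipschitz, and
$$f_\theta(x+b^{-k}t)-f_\theta(x)=\lambda^kf_{\sigma^k(\theta+x)}(t).\tag{2.1}$$

Let $\phi_n$ be the $n$th Fourier coefficient of $\phi$, and set $\phi_u=0$ for $u\notin\mathbb Z$. For $\xi\ne0$ put
$$\gamma(\xi)=\sum_{j\in\mathbb Z}\lambda^j\phi_{b^{-j}\xi}.$$
The series converges absolutely because $|\phi_n|\le C/|n|$. Also $\gamma(b\xi)=\lambda\gamma(\xi)$.

**Lemma 2.1.** *Under the hypotheses of Theorem A, and also whenever $W$ is not Lipschitz, there is an integer $n_*\ne0$ with $\gamma(n_*)\neq0$.*

*Proof.* Otherwise $\gamma\equiv0$, by the scaling relation. The Fourier coefficient of $\theta\mapsto f_\theta(t)$ is $(e^{2\pi i\xi t}-1)\gamma(\xi)$ at $\xi\ne0$, and is $0$ at $\xi=0$. Hence $f_0\equiv0$, that is,
$$W(t)=W(0)-\sum_{j<0}\lambda^j(\phi(b^jt)-\phi(0)).$$
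Since $\lambda b>1$, the right side is Lipschitz. If $\phi$ is analytic, the series converges locally uniformly on a complex strip, so $W$ is analytic. ∎

## 3. Cancellation on a tree

### The kernel

Let $R\ge2$. Let $\chi\ne0$ satisfy $\hat\chi\in C_c^\infty((-1,1))$, and define
$$V(t)=(2^{-j}\chi^{(j)}(t))_{j\ge0}\in\ell^2,\qquad K(t)=e^{it}V(t/R).$$
The first coordinate $K_0(t)=e^{it}\chi(t/R)$ can be any nonzero function with $\hat K_0\in C_c^\infty((1-1/R,1+1/R))$.

Integration by parts gives $|\chi^{(j)}(t)|\le C(1+j)^4(1+|t|)^{-4}$. Since $\chi$ is entire, $V$ never vanishes. Thus
$$0<\|K(t)\|\le C(1+|t|)^{-4}.$$
We have $V'=\mathsf AV$, where $\mathsf A$ is twice the left shift. Therefore
$$K(t+h)=U(h)K(t),\qquad U(h)=e^{ih}e^{h\mathsf A/R}.$$
For $|h|,|h'|\le2$, with an absolute constant $C$,
$$\|U(h)-e^{ih}\|\le C/R,\qquad \|U(h)-U(h')\|\le C|h-h'|.\tag{3.1}$$

### The tree

Let $B\ge4$ be an integer. Divide a half-open interval $J$ into $B$ equal children, and repeat this to depth $n$. The resulting intervals are the *nodes*, and those of level $n$ are the *leaves*. Let $x_I$ denote the left endpoint of a node $I$.

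Given a continuous real function $F$ on $\bar J$, put $G_I=\int_IK(F(x))\,dx$. For a leaf, set $M_I=\int_I\|K(F(x))\|\,dx$. For any other node, set
$$S_I=\sum_{I'\text{ child of }I}M_{I'},\qquad M_I=\max(\|G_I\|,S_I/2).$$
By induction, $\|G_I\|\le M_I\le S_I\le2M_I$.

Call a non-leaf node $I$ *coherent* if $\log(S_I/M_I)\le R^{-2}$. In that case $M_I=\|G_I\|$.

Choose a random path $J=X_0\supset\dots\supset X_n=X$, passing from $I$ to a child $I'$ with probability $M_{I'}/S_I$. The product of these probabilities telescopes:
$$M_J\Pr(X)=M_Xe^{-\Lambda(X)},\qquad \Lambda(X)=\sum_{\ell<n}\log\frac{S_{X_\ell}}{M_{X_\ell}}.\tag{3.2}$$
The path contains at most $R^2\Lambda(X)$ incoherent nodes.

For a real function $h$, let $\operatorname{sd}_I(h)$ be the standard deviation of $h(x_{I'})$, where $I'$ is the random child of $I$.

**Lemma 3.1.** *Suppose that $I$ is coherent both for $F$ and for $\tilde F=F+h$, where $\sup_I|h|\le2$ and $|I|\operatorname{Lip}(h|_I)\le T\le1$. Then, with an absolute constant $C_0$,*
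$$\operatorname{sd}_I(h)\le C_0(T/B+1/R).$$

*Proof.* Put $\epsilon=T/B+1/R$. We may assume that $\epsilon$ is small, since $\operatorname{sd}_I(h)\le1$. Tildes denote quantities computed from $\tilde F$.

Let $H$ be a node strictly below $I$, whose leaves lie $j_0\ge0$ levels below it. The $M$-values of its depth-$j$ descendants sum to at most $2^jM_H$. On each such descendant, let $h_j$ be the value of $h$ at the left endpoint. Then $|h_j-h_{j-1}|\le TB^{-j}$ and $|h-h_{j_0}|\le TB^{-j_0-1}$. We have
$$\tilde G_H-U(h(x_H))G_H=\sum_{j=1}^{j_0}\int_H(U(h_j)-U(h_{j-1}))K(F)+\int_H(U(h)-U(h_{j_0}))K(F).$$
The operator in the $j$th term is constant on each depth-$j$ descendant, so that term has norm at most $CT(2/B)^jM_H$. By the definition of $M$ on leaves, the last term has norm at most $CTB^{-1}(2/B)^{j_0}M_H$. Together with (3.1), this gives
$$\|\tilde G_H-e^{ih(x_H)}G_H\|\le C\epsilon M_H.\tag{3.3}$$

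For leaves, (3.1) gives $\tilde M_H\le(1+C\epsilon)M_H$. By (3.3) and the recursion, this inequality passes, with the same constant, to every $H$ strictly below $I$. By symmetry, $M_H\le(1+C\epsilon)\tilde M_H$.

For a child $H$ of $I$, put $u_H=G_H/M_H$. It follows that $\|\tilde u_H-e^{ih(x_H)}u_H\|\le C\epsilon$, and that the two transition laws at $I$ are comparable.

Let $u=G_I/\|G_I\|$. Since $\|u_H\|\le1$, coherence gives
$$\sum_H\frac{M_H}{S_I}\|u_H-u\|^2\le2-2\frac{\|G_I\|}{S_I}\le2R^{-2}.$$
The same holds with tildes. Hence the root mean square of $\|e^{ih(x_H)}u-\tilde u\|$ is at most $C\epsilon$.

For two independent random children $H,H'$, the root mean square of $|e^{ih(x_H)}-e^{ih(x_{H'})}|$ is therefore at most $C\epsilon$. Since $|h(x_H)-h(x_{H'})|\le1$, the lemma follows. ∎

We need one more observation. Suppose that some nodes are declared *thin*, and that each thin node has a set of *marked* children of total transition probability at least $q$. Let $\operatorname{thin}(X)$ and $\operatorname{mark}(X)$ count the thin and the marked nodes on the path to $X$. Then
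$$\Pr\big(\operatorname{mark}(X)<q\operatorname{thin}(X)-n^{2/3}\big)\le n^{-1/3}.\tag{3.4}$$
Indeed, subtracting from $\operatorname{mark}(X)$ the successive conditional probabilities of taking a marked step gives a martingale of variance at most $n$. Chebyshev's inequality gives (3.4).

## 4. A power saving

In §§4–5 we assume the hypotheses of Theorem A and write $b=P/Q$ in lowest terms.

**Lemma 4.1.** *There are integers $d,p_0\ge1$ and $c>0$ such that, whenever $p\ge p_0$, $b^p\tau\in\mathbb Z\setminus P\mathbb Z$ and $x\in\mathbb R$,*
$$\max_{1\le v\le d}b^{-pv}\big|W_p^{(v)}(x+\tau)-W_p^{(v)}(x)\big|\ge c\lambda^p.$$

*Proof.* Let $Y(t)=\sum_{j<0}(\lambda b)^j\phi'(b^jt)$. On a complex strip this is a uniformly convergent series of periodic holomorphic functions. So the functions
$$H(t)=Y(t+x+u)-Y(t+x),\qquad x\in\mathbb R,\quad u\in\mathbb Z\setminus P\mathbb Z,$$
form a relatively compact family in the supremum norm on the strip.

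Take $\xi=n_*b^{-l}$, with $l\ge1+\log_2|n_*|$ so large that $|\xi|<1$. The mean value over $\mathbb R$ of $Y(t)e^{-2\pi i\xi t}$ is $2\pi i\xi\gamma(\xi)\ne0$.

If $P\nmid u$, comparing prime factors shows that $P^l\nmid n_*u$. So $\xi u$ is at distance at least $P^{-l}$ from $\mathbb Z$. Thus the mean value of $H(t)e^{-2\pi i\xi t}$ is bounded away from zero, and no uniform limit of the family vanishes identically.

By compactness and analyticity, there is $d$ such that $\max_{0\le v<d}|H^{(v)}(0)|$ is bounded below on the family. Finally, $(\lambda b)^{-p}W_p'(b^{-p}t)\to Y(t)$ uniformly on $\mathbb R$, together with each derivative. ∎

Call a pair $(J,f)$ *admissible* if $J\subset[0,1]$ is an interval and $f=W+g$ on $J$, with $\operatorname{Lip}g\le|J|^{\alpha-1}$. Admissibility passes to subintervals, and admissible functions are uniformly $\alpha$-Hölder.

Let $s$ be the infimum of the exponents $s'$ for which there is a constant $C$ such that
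$$|\{x\in J:|f(x)-y|\le r^\alpha\}|\le Cr(|J|/r)^{s'}\tag{4.1}$$
for all admissible pairs, all $y$, and all $0<r\le|J|$. Clearly $s\le1$. Since $|f(J)|\le C|J|^\alpha$, we have $s\ge1-\alpha>0$.

For each $s'>s$ there are two consequences. First, let $J'\subset J$ be an interval and let $w\ge r$. A family of disjoint subintervals of $J'$ of length $w$, each meeting $\{|f-y|\le r^\alpha\}$, has at most
$$C_{s'}(|J'|/w)^{s'}\tag{4.2}$$
members, because $|f-y|\le Cw^\alpha$ on all of them. Second,
$$\int_J\big(1+|f-y|/r^\alpha\big)^{-4}dx\le Cr(|J|/r)^{s'}.\tag{4.3}$$
The main estimate says that oscillation improves on the exponent $s$.

**Proposition 4.2.** *There is $R$ such that, for each choice of $\chi$, there are $C,c>0$ with*
$$\Big\|\int_JK\Big(\frac{f(x)-y}{r^\alpha}\Big)dx\Big\|\le Cr(|J|/r)^{s-c}$$
*for all admissible $(J,f)$, all $y$, and all $0<r\le|J|$.*

*Proof.* We first choose constants. Put $\eta=\alpha/(2d)$ and $c_1=1/(2d^2)$, and define $a>0$ by $P^{2a}=b^{s(1-\alpha)/4}$. Choose an integer $t_0$, and then $\varepsilon>0$, such that
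$$a(1+\eta/2)^{t_0}>1,\qquad(1+2d^2t_0)\varepsilon<s(1-\alpha)/4.\tag{4.4}$$
Let $B$ be a large power of $P$, and put $R=B^{d+1}$. The largeness conditions on $B$ below depend only on $\phi,b,\lambda$.

Suppose that the conclusion fails for some $\chi$. Then there is a sequence of data $(J,f,y,r)$ along which $N=\log_b(|J|/r)\to\infty$ and the integral has norm at least $rb^{(s-o(1))N}$. All asymptotic statements refer to this sequence, with $B$ fixed.

**Step 1: normalization.** Define the integer $k\ge N$ by $b^{-k}\le r<b^{1-k}$. Put
$$m_0=\lfloor aN\rfloor,\qquad m_1=\lfloor(1-\alpha)N/2\rfloor,\qquad k_1=k+m_0,\qquad F=\frac{W_{k_1}+g-y}{r^\alpha}.$$
Note that $m_0\le m_1$. The function $F$ differs from $(f-y)/r^\alpha$ by $O(\lambda^{m_0})$, which is exponentially small in $N$. By (3.1) and (4.3), we still have $\|\int_JK(F)\|\ge rb^{(s-o(1))N}$.

Using the base-$P$ expansion of $|J|/Q^{k_1}$, divide $J$ into $O(N)$ intervals whose lengths are at least $r$ and belong to $Q^{k_1}P^{\mathbb Z}$, and a remainder of length at most $Pr$. One of these intervals satisfies the same lower bound. By (4.3), its length is $rb^{N-o(N)}$. Rename it $J$, keeping $N,k,m_0,m_1$ unchanged.

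Build the tree on $J$. Its level-$\ell$ nodes have length $w_\ell=B^{-\ell}|J|$, and we choose the depth $n$ so that $r\le w_n<Br$. Then $B^n=b^{N-o(N)}$.

For a leaf $X$, put $Z(X)=\lfloor F(x_X)\rfloor$. The oscillation of $F$ on a leaf is bounded, so $M_X\le Cr(1+|Z(X)|)^{-4}$. By (3.2),
$$\Pr(X)\le B^{-(s-o(1))n}(1+|Z(X)|)^{-4}e^{-\Lambda(X)}.\tag{4.5}$$
If $Z(X)=z$, then $f(x_X)$ is within $r^\alpha$ of $y+(z+\frac12)r^\alpha$. So (4.2) applies to the nodes containing a leaf with $Z=z$. In particular, there are at most $B^{(s+o(1))n}$ such leaves, uniformly in $z$.

**Step 2: many paths are mostly coherent and spread out.** By (4.5) and this count, $\Pr(\Lambda>\varepsilon n/R^2)\to0$. So with probability tending to 1, the path has at most $\varepsilon n$ incoherent nodes.

Call $I$ *thin* if some union of $d$ intervals, each of length $B^{-1/(3d)}|I|$, contains children of total transition probability at least $3/4$. Fix one such union and mark the children in it.

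Take $s'=s+s\varepsilon/(24d)$ and fix $z$. By (4.2), each node has at most $C_{s'}B^{s'}$ children containing a leaf with $Z=z$. At most $dC_{s'}B^{s'(1-1/(3d))}$ of these children are marked. Sum over the possible sets of marked levels. The number of leaves with $Z=z$ and $\operatorname{mark}\ge\varepsilon n/2$ is then at most
$$(2dC_{s'})^nB^{s'n-s'\varepsilon n/(6d)}\le B^{(s-s\varepsilon/(12d))n},$$
provided $B$ is large. By (4.5), $\Pr(\operatorname{mark}\ge\varepsilon n/2)\to0$. By (3.4), $\Pr(\operatorname{thin}>\varepsilon n)\to0$.

Thus, with probability at least $1/2$, the path has at most $2\varepsilon n$ nodes that are thin or incoherent. By (4.5), at least $B^{(s-o(1))n}$ such leaves share one value of $Z$. There are at most $2^n$ possibilities for the set of levels of these nodes, and we may assume $B^\varepsilon>2$.

We obtain a set $E$ of left endpoints of leaves, and a set of at most $2\varepsilon n$ *exceptional levels*, such that:

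* $\#E\ge B^{(s-\varepsilon)n}$;
* $\lfloor F\rfloor$ is constant on $E$;
* at each non-exceptional level $\ell<n$, every node meeting $E$ is coherent and not thin.

If $I$ is not thin and $B$ is large, then
$$\operatorname{sd}_I(\Pi)\ge B^{-1/2}\quad\text{for}\quad\Pi(t)=\sum_{v=1}^da_v\Big(\frac{t-x}{|I|}\Big)^v,\quad x\in I,\quad\max_v|a_v|=1.\tag{4.6}$$
Indeed, if (4.6) fails, then with probability at least $3/4$ the value $\Pi(x_{I'})$ is within $2B^{-1/2}$ of its mean. The set of $t\in I$ where $\Pi(t)$ is this close to the mean consists of at most $d$ intervals. By rescaling and the equivalence of norms on polynomials of degree at most $d$, each has length at most $C_dB^{-1/(2d)}|I|$. For large $B$ this makes $I$ thin.

**Step 3: a gap for jets.** For $0\le p\le k_1$, let
$$\Gamma_p=Q^{k_1}P^{-p}\mathbb Z=Q^{k_1-p}b^{-p}\mathbb Z.$$
These groups increase with $p$. If $\tau\in\Gamma_p$, then $b^j\tau\in\mathbb Z$ for $p\le j\le k_1$. If $w_\ell\le b^{-p}$, then $\Gamma_p\subset w_\ell\mathbb Z$, because $w_\ell\in Q^{k_1}P^{\mathbb Z}$.

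Fix an integer $m\in[m_0,m_1]$ and put $p=k-m$. Define
$$\Psi_\ell(x)=\Big(\frac{w_\ell^vW_p^{(v)}(x)}{v!\,r^\alpha}\Big)_{v=1}^d,\qquad\Delta_\ell(x,x')=\|\Psi_\ell(x')-\Psi_\ell(x)\|_\infty.$$

Let $x,x'\in E$ be distinct, with $\tau=x'-x\in\Gamma_p$. Let $q\le p$ be least with $\tau\in\Gamma_q$. Since $|\tau|<1$, we have $q\ge1$. Since $P$ and $Q$ are coprime, $b^q\tau\in\mathbb Z\setminus P\mathbb Z$. By periodicity,
$$W_{k_1}(\cdot+\tau)-W_{k_1}=W_p(\cdot+\tau)-W_p=W_q(\cdot+\tau)-W_q.$$
If $q\ge p_0$ and $w_\ell\le b^{-p}$, Lemma 4.1 therefore gives
$$\Delta_\ell(x,x')\ge c\,r^{-\alpha}\lambda^q(b^qw_\ell)^d.\tag{4.7}$$

*Claim. Let $N$ be large, and let $\ell<n$ be non-exceptional with $w_\ell\le b^{-p}/B$. If $\Delta_\ell(x,x')\le c_1$, then $\Delta_\ell(x,x')\le c_1B^{-d}$.*

Suppose instead that $\Delta=\Delta_\ell(x,x')$ lies in $(c_1B^{-d},c_1]$. We have
$$w_\ell r^{-\alpha}|J|^{\alpha-1}\le b^{m_1}(|J|/r)^{\alpha-1}\to0.\tag{4.8}$$
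Hence $q\ge p_0$, since otherwise $\Delta\le Cw_\ell r^{-\alpha}\to0$.

Let $I$ be the level-$\ell$ node containing $x$. Then $I+\tau$ is the level-$\ell$ node containing $x'$. So $I$ is coherent both for $F$ and for $F(\cdot+\tau)$.

Put $h=F(\cdot+\tau)-F$ on $I$. Taylor's formula gives
$$h=h(x)+\Delta\,\Pi+h_1,$$
with $\Pi$ as in (4.6), $h_1(x)=0$, and
$$w_\ell\operatorname{Lip}h_1\le Cr^{-\alpha}\lambda^q(b^qw_\ell)^{d+1}+o(1)\le C'\Delta/B.$$
The term $o(1)$ is the contribution of $g$, bounded by (4.8). The last inequality uses (4.7), $b^qw_\ell\le1/B$ and $\Delta>c_1B^{-d}$. The constant $C'$ does not depend on $B$.

For large $B$ we get $w_\ell\operatorname{Lip}h\le2d^2\Delta\le1$. Also $|h(x)|<1$, so $\sup_I|h|\le2$. Now (4.6) and Lemma 3.1 yield
$$\Delta B^{-1/2}-C'\Delta/B\le\operatorname{sd}_I(h)\le C_0\big(2d^2\Delta/B+B^{-d-1}\big)\le4d^2C_0\Delta/B.$$
This is false for large $B$, which proves the claim.

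**Step 4: counting cosets.** Let $\mathcal N(m)$ be the number of cosets of $\Gamma_{k-m}$ that meet $E$. It is nondecreasing in $m$. We show that
$$\mathcal N(m+\lfloor\eta m\rfloor)\le B^{2d^2\varepsilon n}\mathcal N(m)\qquad(m_0\le m\le m_1).\tag{4.9}$$

Let $p=k-m$, and let $\ell_0$ be the level with $b^{-p}/B<w_{\ell_0}\le b^{-p}$. For large $N$ we have $0\le\ell_0<n-1$. Consider the part of $E$ in one coset of $\Gamma_p$. Its $\Delta_{n-1}$-diameter is at most $c_1$, because $\|\Psi_{n-1}\|_\infty=O((\lambda b)^{-m})\to0$.

Now decrease $\ell$ from $n-1$ to $\ell_0$, maintaining a partition of this part into sets of $\Delta_\ell$-diameter at most $c_1$. Passing from $\ell$ to $\ell-1$ multiplies the $v$th coordinate of $\Psi_\ell$ by $B^v$. If $\ell$ is non-exceptional, the claim shows that no subdivision is needed. If $\ell$ is exceptional, it suffices to divide each set into $B^{d^2}$ pieces. We end with at most $B^{2d^2\varepsilon n}$ sets.

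Let $x\ne x'$ lie in one final set, and define $q$ as in Step 3. If $q\ge p_0$, then (4.7) gives
$$c_1\ge c\,b^{\alpha(m-1)}b^{-d(p-q)}B^{-d},$$
so $p-q\ge\alpha m/d-O(1)\ge\eta m$. If $q<p_0$, then $p-q\ge N/2-p_0\ge\eta m$ as well. So each final set lies in one coset of $\Gamma_{p-\lfloor\eta m\rfloor}$. This proves (4.9).

Since $E$ lies in one coset of $w_n\mathbb Z$,
$$\mathcal N(m_0)\le Q^{2m_0}b^{m_0-k}/w_n\le P^{2m_0}\le b^{s(1-\alpha)N/4}.$$
At most $t_0$ applications of (4.9) take us from $m_0$ past $m_1$. Hence
$$\mathcal N(m_1)\le b^{(s(1-\alpha)/4+2d^2t_0\varepsilon+o(1))N}.$$

On the other hand, the points of a coset of $\Gamma_{k-m_1}$ are $b^{m_1-k}$-separated. So each node of the corresponding level $\ell_0$ contains at most one of them. By (4.2), at most $b^{s(N-m_1)+o(N)}$ nodes of that level meet $E$. Dividing $\#E$ by this number gives
$$\mathcal N(m_1)\ge b^{(s(1-\alpha)/2-\varepsilon-o(1))N}.$$
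The two bounds contradict (4.4). ∎

## 5. Proofs of Theorem A and the Corollary

*Proof of Theorem A.* Take $R$ from Proposition 4.2 and put $\zeta=1+1/(2R)$. Choose $\Phi$ such that $\hat\Phi$ is smooth, real and even, equals 1 on $[-1,1]$, and vanishes outside $[-\zeta,\zeta]$. Define $\psi$ by $\hat\psi(\xi)=\hat\Phi(\xi)-\hat\Phi(\zeta\xi)$. Then $\psi$ is even, and $\psi=2\operatorname{Re}K_0$ for a suitable $\chi$.

Let $(J,f)$ be admissible. Put $\nu=f_*(\mathrm{Leb}|_J)$, $\delta_j=\zeta^{-j}|J|^\alpha$ and $r_j=\delta_j^{1/\alpha}$. Then
$$\nu*\Phi_{\delta_j}=\nu*\Phi_{\delta_0}+\sum_{l=1}^j\nu*\psi_{\delta_l}.\tag{5.1}$$
The first term is bounded by $C|J|^{1-\alpha}$. By Proposition 4.2,
$$\|\nu*\psi_{\delta_l}\|_\infty\le C|J|^{1-\alpha}\zeta^{\,l(s-c-1+\alpha)/\alpha}.\tag{5.2}$$

Suppose that $s>1-\alpha$. Decrease $c$ so that $s-c>1-\alpha$. Summing (5.2) gives
$$\|\nu*\Phi_{\delta_j}\|_\infty\le Cr_j^{1-\alpha}(|J|/r_j)^{s-c}.$$
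Choose a Schwartz function $\omega\ge1_{[-1,1]}$ with $\hat\omega$ supported in $[-1,1]$. Since $\omega=\Phi*\omega$,
$$\nu([y-\delta_j,y+\delta_j])\le\delta_j\,(\nu*\Phi_{\delta_j}*\omega_{\delta_j})(y)\le Cr_j(|J|/r_j)^{s-c}.$$
So (4.1) holds with exponent $s-c$, contrary to the definition of $s$.

Therefore $s=1-\alpha$, and the right side of (5.2) equals $C|J|^{1-\alpha}\zeta^{-lc/\alpha}$. Thus (5.1) converges uniformly to a density $L_J\le C|J|^{1-\alpha}$. By Bernstein's inequality, the derivative of the $l$th term is bounded by $C\delta_l^{-1}|J|^{1-\alpha}\zeta^{-lc/\alpha}$. Splitting the series where $\delta_l\approx|y-y'|$ gives the Hölder bound, with $\kappa=\min(c/\alpha,1/2)$.

For an arbitrary Lipschitz $g$, divide $J$ into boundedly many equal intervals on which $f$ is admissible, and add the densities. ∎

*Proof of the Corollary.*

(1) Let $\mu$ be the lift of Lebesgue measure to the graph. By Theorem A, a set of diameter $r\le1$ has $\mu$-measure at most $Cr\cdot r^{1-\alpha}=Cr^D$. This gives the lower bound. For the upper bound, the graph over an interval of length $r$ is covered by $Cr^{\alpha-1}$ squares of side $r$.

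(2) Take a square $J\times J'$ of side $\rho\le1$, and let $r<\rho$. Divide $J$ into intervals of length comparable to $r$. If the graph over one of them meets the square, then $f$ stays within $Cr^\alpha$ of $J'$ on it. By Theorem A, there are at most $C\rho^{1-\alpha}\max(\rho,r^\alpha)/r$ such intervals.

Over each of them, the part of the graph inside the square is covered by $C\min(\rho,r^\alpha)/r$ squares of side $r$. The product of the two bounds is $C(\rho/r)^D$. So the Assouad dimension is at most $D$. By (1), it is at least $D$.

(3) In the same way, $f^{-1}(y)\cap J$ is covered by $C(|J|/r)^{1-\alpha}$ intervals of length $r$, for every $r\le|J|$.

(4) For fixed $y$, the function $J\mapsto L_J(y)$ is nonnegative and additive. It is at most $C|J|^{1-\alpha}$, and it vanishes when $y\notin f(\bar J)$. So it defines a measure on $f^{-1}(y)$, and the mass distribution principle gives
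$$\mathcal H^{1-\alpha}(f^{-1}(y))\ge L_{[0,1]}(y)/C.$$

It remains to bound the closed set $\mathcal Z=\{y\in f([0,1]):L_{[0,1]}(y)=0\}$. Let $y=f(x)$, and let $J\ni x$ have length $w$. The function $L_J$ has integral $w$ and is supported within $Cw^\alpha$ of $y$. So its maximum is at least $cw^{1-\alpha}$. By the Hölder bound, it is positive on an interval of length $c'w^\alpha$. That interval misses $\mathcal Z$. Thus $\mathcal Z$ is uniformly porous, and so has dimension less than 1. ∎

**Analyticity is needed.** Let $b\ge4$ be even and $1/b<\lambda<1/2$. Let $\phi\ge0$ be smooth, not identically zero, and zero on $[0,1/2]$. Then $W(0)=0$ and $W(b^{-j}x)\ge\lambda^j\phi(x)$, so $W$ is not Lipschitz. But $W$ vanishes at every point whose base-$b$ digits are all less than $b/2$. These points form a set of dimension $1-\log_b2>D-1$.

## 6. Proof of Theorem B

Assume now that $\phi$ is Lipschitz, $W$ is not Lipschitz, and $1/b$ is not an algebraic integer. The last condition is equivalent to $1/b\notin\mathbb Z[b]$.

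Let $\mathcal F_p$ be the $\sigma$-algebra on $\Omega$ generated by the coordinates $\theta_j$ with $j\ge p$. Define, almost everywhere,
$$Y_p(\theta)=\sum_{j<p}(\lambda b)^j\phi'(\theta_j)=(\lambda b)^pY_0(\sigma^p\theta).$$

**Lemma 6.1.** *The conditional law of $Y_0$ given $\mathcal F_0$ almost surely has no atoms.*

*Proof.* Let $A_p=A_0\circ\sigma^p$ be the largest mass of an atom in the law of $Y_p$ given $\mathcal F_p$. Choose an $\mathcal F_0$-measurable $y_0$ with $\mathbb P(Y_0=y_0\mid\mathcal F_0)=A_0$.

For $p\le0$, both $y_0$ and $Y_0-Y_p$ are $\mathcal F_p$-measurable. Hence $\mathbb P(Y_0=y_0\mid\mathcal F_p)\le A_p$. The two sides have the same expectation, so they are equal. By martingale convergence, $A_0\circ\sigma^p\to1_{\{Y_0=y_0\}}$ almost surely as $p\to-\infty$. The ergodic theorem then shows that $\mathbb EA_0\in\{0,1\}$.

Suppose that $\mathbb EA_0=1$. Then $Y_0$ is $\mathcal F_0$-measurable, so its Fourier coefficients vanish outside $\mathbb Z[b]$. For $\xi\notin\mathbb Z[b]$ that coefficient is $2\pi i\xi\gamma(\xi)$, because $b^{-j}\xi\notin\mathbb Z$ for $j\ge0$. By Lemma 2.1, it follows that $n_*b^{-j}\in\mathbb Z[b]$ for every $j\ge0$.

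The increasing chain of ideals $n_*b^{-j}\mathbb Z[b]$ in the Noetherian ring $\mathbb Z[b]$ must stabilize. This gives $1/b\in\mathbb Z[b]$, a contradiction. ∎

Put $\nu_\theta=(f_\theta)_*(\mathrm{Leb}|_{[0,1]})$.

**Proposition 6.2.** *If $\psi\in L^1(\mathbb R)$ and $\int\psi=0$, then $\sup_\theta\|\nu_\theta*\psi_\delta\|_1\to0$ as $\delta\to0$.*

*Proof.* Put $a=(1-\alpha)/4$. Let $B$ be a large integer and take $R=B$. Steps 1 and 2 show that
$$\mathbb E\|\nu_\theta*\psi_\delta\|_1\to0\tag{6.1}$$
when $\psi(t)=K_0(-t)$, for any choice of $\chi$.

**Step 1: reduction to paths with many good levels.** Choose $n$ with $\delta^{1/\alpha}\le B^{-n}<B\delta^{1/\alpha}$. For each $(\theta,y)$, build the tree of depth $n$ on $J=[0,1)$ for the function $F=f_\theta/\delta-y$. Let $X(x)$ be the leaf containing $x$, and define
$$d\mathfrak m=\|K(F(x))\|\,e^{-\Lambda(X(x))}\,d\mathbb P(\theta)\,dy\,dx.$$
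By (3.2), for fixed $(\theta,y)$ a leaf $X$ receives mass $M_J\Pr(X)$. So the total mass is $\mathbb E\int M_J\,dy$, which dominates the quantity in (6.1). We show that it tends to 0.

Replace the variable $y$ by $z=F(x)$. Then $\mathfrak m$ has density $e^{-\Lambda}\le1$ with respect to the fixed finite measure $\|K(z)\|\,d\mathbb P\,dz\,dx$. So the sets $\{\Lambda>\sqrt n\}$ and $\{|z|>n\}$ have mass $o(1)$.

In this proof, call $I$ *thin* if some interval of length $B^{a-1}|I|$ contains children of total transition probability at least $1-a$. Mark one such set of children; it has at most $B^a$ members.

At most $2^nB^{3an}$ leaves satisfy $\operatorname{mark}\ge(1-2a)n$. If $|z|\le n$, then $|y|=O(B^{\alpha n})$. So on $\{|z|\le n\}$ these leaves contribute mass
$$O\big(2^nB^{(3a-1+\alpha)n}\big)=O\big((2B^{-a})^n\big),$$
which is $o(1)$ if $B^a>2$.

By (3.4), outside a set of mass $o(1)$ we have $(1-a)\operatorname{thin}\le(1-2a)n+n^{2/3}$. For large $n$ this gives $\operatorname{thin}\le(1-a)n$.

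Call a level $\ell<n$ *good* if the node of that level containing $x$ is coherent and not thin. We have shown that, outside a set of mass $o(1)$, at least $an/2$ levels are good. By dominated convergence, it suffices to prove that for each fixed $(x,z)$,
$$\mathbb P(\text{at least }an/2\text{ levels are good})\to0.\tag{6.2}$$

**Step 2: good levels are rare.** Translating $\theta$ by $x$ preserves $\mathbb P$, so we may take $F(t)=z+f_\theta(t-x)/\delta$. The constants in this step do not depend on $B$.

Let $f_\theta^{<p}$ be the part of the series for $f_\theta$ with $j<p$. Its Lipschitz constant is at most $C_1(\lambda b)^p$, where $C_1=\operatorname{Lip}\phi/(\lambda b-1)$. Put $w_\ell=B^{-\ell}$, and let $p_\ell$ be the largest integer with
$$2C_1(\lambda b)^{p_\ell}w_\ell\le\delta.$$
Then $(\lambda b)^{p_\ell}\asymp\delta/w_\ell$. For large $B$, the $p_\ell$ are strictly increasing.

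Write $p=p_\ell$. Call $\ell$ *regular* if $Y_p(\theta)$ is defined and
$$|f_\theta^{<p}(t)-Y_p(\theta)t|\le\delta/B\qquad(|t|\le w_\ell).$$
By dominated convergence in the series, $f_\theta^{<0}$ is almost surely differentiable at 0, with derivative $Y_0$. Moreover,
$$f_\theta^{<p}(t)=\lambda^pf^{<0}_{\sigma^p\theta}(b^pt),\qquad(b^pw_\ell)^{1-\alpha}\le CB^{-\alpha(n-\ell)}.$$
So the probability that $\ell$ is irregular tends to 0 as $n-\ell\to\infty$. The expected number of irregular levels is therefore $o(n)$.

Let $\mathcal G_\ell$ be the event that $\ell$ is good and regular. Suppose that $\theta,\theta'\in\mathcal G_\ell$ agree in all coordinates $j\ge p$. Let $I$ be the level-$\ell$ node containing $x$, and let $h$ be the difference of the two functions $F$. Then $h(x)=0$ and $w_\ell\operatorname{Lip}h\le1$. Lemma 3.1 gives $\operatorname{sd}_I(h)\le2C_0/B$.

By regularity, $h$ is within $2/B$ on $I$ of a linear function of slope $(Y_p(\theta')-Y_p(\theta))/\delta$. Since $I$ is not thin, Chebyshev's inequality gives $\operatorname{sd}_I(t\mapsto t)\ge\frac14\sqrt a\,B^{a-1}w_\ell$. Consequently,
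$$|Y_p(\theta')-Y_p(\theta)|\le CB^{-a}(\lambda b)^p.$$

Put $y_\ell=\mathbb E(Y_p1_{\mathcal G_\ell}\mid\mathcal F_p)/\mathbb P(\mathcal G_\ell\mid\mathcal F_p)$, with $0/0=0$. Then $|Y_p-y_\ell|\le CB^{-a}(\lambda b)^p$ almost everywhere on $\mathcal G_\ell$. Also $|Y_{p_{\ell-1}}|\le C(\lambda b)^p/B$. So, up to a null set,
$$\mathcal G_\ell\subset\mathcal E_\ell:=\{|Y_p-Y_{p_{\ell-1}}-y_\ell|\le C'B^{-a}(\lambda b)^p\}\in\mathcal F_{p_{\ell-1}}.$$
Furthermore, $\mathbb P(\mathcal E_\ell\mid\mathcal F_{p_\ell})\le\omega_B\circ\sigma^{p_\ell}$, where
$$\omega_B=\sup_{u\in\mathbb R}\mathbb P\big(|Y_0-u|\le C''B^{-a}\mid\mathcal F_0\big).$$
By Lemma 6.1, we can fix $B$ so large that $\mathbb E\omega_B<a/4$.

The bounded variables $1_{\mathcal E_\ell}-\mathbb P(\mathcal E_\ell\mid\mathcal F_{p_\ell})$ are mutually orthogonal, so their average over $\ell<n$ tends to 0 in $L^2$. The average of $\omega_B\circ\sigma^{p_\ell}$ tends to $\mathbb E\omega_B$ in $L^2$, because $\sigma$ is mixing and the $p_\ell$ are distinct.

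So with probability tending to 1, fewer than $an/3$ of the events $\mathcal G_\ell$ occur and fewer than $an/6$ levels are irregular. This proves (6.2).

**Step 3: all $\psi$ and all $\theta$.** The functions $\psi$ satisfying (6.1) form a closed subspace of $L^1$, invariant under dilation and reflection. By a partition of unity, this subspace contains every $\psi$ with $\hat\psi\in C_c^\infty(\mathbb R\setminus\{0\})$. These functions are dense among those of integral zero. So (6.1) holds whenever $\int\psi=0$.

The function $H(\theta,\delta)=\|\nu_\theta*\psi_\delta\|_1$ is continuous. Lebesgue measure on $[0,1]$ differs by at most $2b^{-k}$ in total variation from the average, over $x\in[0,1]$, of the uniform laws on $[x,x+b^{-k}]$. By (2.1),
$$H(\theta,\lambda^k\delta)\le\int_0^1H(\sigma^k(\theta+x),\delta)\,dx+2b^{-k}\|\psi\|_1.$$
For $\xi\neq0$ we have $\int_0^1e_\xi(\sigma^k(\theta+x))\,dx\to0$ uniformly in $\theta$. Hence the right side tends to $\mathbb EH(\cdot,\delta)$ as $k\to\infty$, uniformly in $\theta$ and in $\delta\in[\lambda\delta_0,\delta_0]$. Now let $\delta_0\to0$. ∎

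*Proof of Theorem B.* We pass from Proposition 6.2 to an entropy bound, then to a moment bound, and then to the local dimension.

**Entropy.** Fix a large constant $C_2$, and put
$$u_k(\theta,x)=\log^+\Big(2\lambda^{-k}\,\nu_\theta\{y:|y-f_\theta(x)|\le C_2\lambda^k\}\Big).$$
We claim that $\int_0^1u_k\,dx=o(k)$, uniformly in $\theta$.

Write $\nu=\nu_\theta$, and translate the dyadic grid by a uniform random number in $[0,1]$. Let $I_j(y)$ be the grid interval of length $2^{-j}$ containing $y$, and put $d_j(y)=2^j\nu(I_j(y))$. Then $d_0\le1$, and
$$\int\log^+\frac{d_{j+1}}{d_j}\,d\nu\le\sum_{|I|=2^{-j}}\big|\nu(I^{\rm left})-\nu(I^{\rm right})\big|.$$
The average of the right side over translations is $\|\nu*\psi_{2^{-j}}\|_1$, where $\psi$ is a Haar function. By Proposition 6.2, for each $j$ some translation gives $\int\log^+d_j\,d\nu=o(j)$, uniformly in $\theta$.

Take $2^{-j}\asymp\lambda^k$. By bounded overlap, the ratio $\nu([y-C_2\lambda^k,y+C_2\lambda^k])/\nu(I_j(y))$ has bounded $\nu$-integral. This proves the claim. Since $0\le u_k/k\le C$, it follows that
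$$\sup_\theta\int_0^1e^{u_k/k}dx\to1.\tag{6.3}$$

**Moments.** Put
$$\rho_{\theta,\delta}(y)=\frac{\nu_\theta([y-\delta,y+\delta])}{2\delta},\qquad\mathcal A_j=\sup_\theta\int\rho_{\theta,\lambda^{jk}}^{\,1+1/k}\,dy.$$
Note that $\mathcal A_0\le1$.

Cover $[0,1]$ by subintervals $J$ of length $b^{-k}$, of which at most two overlap. Let $\rho=\rho_{\theta,\lambda^{(j+1)k}}$. Define $\rho_J$ in the same way, using the image under $f_\theta$ of the uniform law on $J$. Then $\rho\le\sum_J|J|\rho_J$, and (2.1) gives $\int\rho_J^{1+1/k}\le\lambda^{-1}\mathcal A_j$. By Hölder's inequality,
$$\rho(y)^{1+1/k}\le\Big(\sum_{J':\,\rho_{J'}(y)>0}|J'|\Big)^{1/k}\sum_J|J|\,\rho_J(y)^{1+1/k}.$$

If $\rho_J(y)>0$, then $|f_\theta-y|\le C\lambda^k$ throughout $J$. For large $C_2$, the sum in parentheses is therefore at most $\lambda^ke^{u_k(\theta,x)}$ for every $x$ in such a $J$. Integrating in $y$ gives
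$$\mathcal A_{j+1}\le\mathcal A_j\Big(\sup_\theta\int_0^1e^{u_k/k}dx+Cb^{-k}\Big).$$
Given $\varepsilon>0$, use (6.3) to fix $k$ so that $\mathcal A_j\le e^{\varepsilon j}$ for all $j$.

**Local dimension.** If $|y'-y|\le\delta/2$, then $2\delta\rho_{\theta,\delta}(y')\ge\nu_\theta([y-\delta/2,y+\delta/2])$. So for $\delta=\lambda^{jk}$, Fubini's theorem gives
$$\int\Big(\frac{\nu_\theta([y-\delta/2,y+\delta/2])}{2\delta}\Big)^{1/k}d\nu_\theta(y)\le2\mathcal A_j\le2e^{\varepsilon j}.$$

For an integer $m\ge1$, take $j=\lfloor m(1-\alpha)/(\alpha k)\rfloor$, so that $\lambda^{m+jk}\ge b^{-m}$. Let $J$ be any interval of length $b^{-m}$. Apply (2.1) and Markov's inequality. For all $x\in J$ outside a set of measure $2e^{-\varepsilon j}|J|$, we obtain
$$|\{t\in J:|f_0(t)-f_0(x)|\le b^{-m}/2\}|\le2|J|\lambda^{jk}e^{2\varepsilon jk}\le C_k\,b^{-mD}e^{2\varepsilon m/\alpha}.$$

Use this for a family of intervals $J$ whose middle halves tile $\mathbb R$. Since $j$ grows linearly with $m$, the Borel–Cantelli lemma applies on every bounded interval. As $\varepsilon$ is arbitrary, the lift of Lebesgue measure to the graph of $f_0$ has lower local dimension at least $D$ almost everywhere.

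So the graph of $f_0$ over any Borel set of positive measure has Hausdorff dimension at least $D$. Hölder continuity gives the reverse inequality. Since $W-f_0$ is Lipschitz, the graphs of $W$ and $f_0$ are bi-Lipschitz equivalent. ∎
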